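\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cro}{\operatorname{cr}}

\title[Undistorted divergent groups]{Undistorted divergent groups are hyperbolic, and undistorted transverse groups are Anosov}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that a finitely generated, quasi-isometrically embedded subgroup of $\SL_d(\R)$ is word hyperbolic as soon as one of its singular value gaps tends to infinity, at any rate. The theorem of Kapovich--Leeb--Porti and Bochi--Potrie--Sambarino requires the logarithm of the gap to grow linearly. We also prove that such a group is Anosov if and only if its limit set is transverse. As applications, a group preserving a strictly convex projective domain is strongly convex cocompact exactly when it is undistorted, and undistorted groups acting properly on $\mathbb{H}^{p,q}$, $p>q$, are word hyperbolic.
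\end{abstract}
\maketitle

\section{Introduction}

In a Lie group of real rank one, a finitely generated subgroup is convex cocompact if and only if it is quasi-isometrically embedded, and such a subgroup is word hyperbolic. Both statements break down in higher rank, where the role of convex cocompact groups is played by the Anosov representations of Labourie \cite{Lab} and Guichard--Wienhard \cite{GW}. A basic problem is to decide what must be added to the quasi-isometric embedding property in order to recover the rank one picture.

Kapovich--Leeb--Porti \cite{KLP2} gave an answer, later reproved by Bochi--Potrie--Sambarino \cite{BPS}: it suffices that the Cartan projection move away from a wall of the Weyl chamber \emph{at linear speed}. The group is then word hyperbolic and the representation is Anosov. This paper determines what happens when the Cartan projection moves away from the wall with no control on the speed. We show that hyperbolicity still holds, and that the Anosov property holds precisely when the limit set is transverse. No assumption is made on the abstract group, on the Zariski closure, or on the existence of limit maps.

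\subsection{Hyperbolicity of undistorted divergent groups}
Let $\Gamma$ be an infinite group with a finite symmetric generating set $S$ and word length $|\cdot|$. Write $\sigma_1(g)\geq\dots\geq\sigma_d(g)$ for the singular values of $g\in\GL_d(\R)$, and fix $1\leq k\leq d-1$. A representation $\rho:\Gamma\to\GL_d(\R)$ is \emph{undistorted} if there are $K\geq1$ and $C\geq0$ such that
\begin{equation}\label{undist}
\log\frac{\sigma_1(\rho(\gamma))}{\sigma_d(\rho(\gamma))}\geq \frac{|\gamma|}{K}-C\qquad\text{for all }\gamma\in\Gamma .
\end{equation}
For representations into $\SL_d(\R)$ this says that $\rho$ is a quasi-isometric embedding. The representation is \emph{$P_k$-divergent} (or \emph{$P_k$-regular}) if $\frac{\sigma_k}{\sigma_{k+1}}(\rho(\gamma))\to\infty$ as $|\gamma|\to\infty$.

\begin{theorem}\label{thmA}
A finitely generated group which admits an undistorted $P_k$-divergent representation is word hyperbolic.

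More precisely, for all $d\geq 2$ and $K,L\geq1$ there is $A>0$ with the following property. Suppose that $\rho:\Gamma\to\GL_d(\R)$ satisfies \eqref{undist} for some $C$, that $\sigma_1(\rho(s))\leq e^L$ for all $s\in S$, and that for some $k$
$$\log\frac{\sigma_k(\rho(\gamma))}{\sigma_{k+1}(\rho(\gamma))}\geq A\qquad\text{for all but finitely many }\gamma\in\Gamma .$$
Then $\Gamma$ is word hyperbolic.
\end{theorem}

Thus an undistorted subgroup of $\SL_d(\R)$ which is not hyperbolic has infinitely many elements at \emph{bounded} distance from each wall of the Weyl chamber. The results of \cite{KLP2,BPS} give elements at sublinear distance. Theorem \ref{thmA} does not use the group structure: every geodesic metric space with a regular quasi-isometric embedding into $\SL_d(\R)/\mathsf{SO}(d)$ is Gromov hyperbolic (Corollary \ref{metric}).

The method also applies inside divergent groups which are distorted. Following Durham--Taylor \cite{DT}, a finitely generated subgroup $\Gamma'$ of $\Gamma$ is \emph{stable} if it is quasi-isometrically embedded in $\Gamma$ and any two quasigeodesics of $\Gamma$ with the same endpoints in $\Gamma'$ are at a Hausdorff distance bounded in terms of their constants.

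\begin{theorem}\label{thmStable}
Let $\rho:\Gamma\to\GL_d(\R)$ be a $P_k$-divergent representation of a finitely generated group. Every finitely generated subgroup $\Gamma'$ for which $\rho|_{\Gamma'}$ is undistorted is stable in $\Gamma$. In particular, $\gamma\in\Gamma$ is a Morse element whenever $\rho(\gamma)$ has two eigenvalues of different moduli.
\end{theorem}

\subsection{A characterization of Anosov representations}
If $\sigma_k(g)>\sigma_{k+1}(g)$, let $U_k(g)$ be the span of the $k$ longest axes of the image of the unit ball under $g$. The \emph{limit flags} of a $P_k$-divergent representation $\rho$ are the accumulation points of
$$\big(U_k(\rho(\gamma)),U_{d-k}(\rho(\gamma))\big)\in\mathsf{Gr}_k(\R^d)\times\mathsf{Gr}_{d-k}(\R^d)$$
as $|\gamma|\to\infty$. The representation is \emph{$P_k$-transverse} if it is $P_k$-divergent and any two distinct limit flags $(x,H)$, $(x',H')$ satisfy $x\oplus H'=\R^d$. Transverse groups, also called regular antipodal groups \cite{KLP1,CZZ}, are the higher rank counterpart of arbitrary discrete groups in rank one. Within this class the rank one criterion for convex cocompactness holds without change.

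\begin{theorem}\label{thmB}
For a representation $\rho:\Gamma\to\GL_d(\R)$ of a finitely generated group, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $\Gamma$ is word hyperbolic and $\rho$ is $P_k$-Anosov.
\item $\rho$ is undistorted and $P_k$-transverse.
\item $\rho$ is undistorted and $P_k$-divergent, and $x\oplus H'=\R^d$ for all limit flags $(x,H)$, $(x',H')$ with $x\neq x'$.
\end{enumerate}
\end{theorem}

Theorems \ref{thmA} and \ref{thmB} extend to other Lie groups; the terminology is recalled in \S\ref{sec:ss}.

\begin{corollary}\label{corG}
Let $G$ be a connected linear semisimple Lie group without compact factors, and let $\theta$ be a set of simple restricted roots containing a root of each simple factor. Let $\rho:\Gamma\to G$ be a quasi-isometric embedding of a finitely generated group.
\begin{enumerate}[label=(\roman*)]
\item If $\rho$ is $P_\theta$-divergent, then $\Gamma$ is word hyperbolic.
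\item If $\theta$ is invariant under the opposition involution, then $\rho$ is $P_\theta$-Anosov if and only if it is $P_\theta$-transverse.
\end{enumerate}
\end{corollary}

\subsection{Strongly convex cocompact groups and proper actions}
A discrete subgroup of $\mathsf{PGL}_d(\R)$ is \emph{strongly convex cocompact} if it acts convex cocompactly on some strictly convex domain of $\mathbb{P}(\R^d)$ with $C^1$ boundary \cite{DGK}. Tsouvalas \cite[Thm.~1.10]{Ts} proved that an undistorted subgroup has this property under three further hypotheses. These are that it is semisimple, that it preserves a strictly convex domain with $C^1$ boundary, and that it preserves a convex set which is Gromov hyperbolic for a Hilbert metric. Strict convexity alone is enough.

\begin{corollary}\label{corConvex}
Let $\Gamma<\mathsf{PGL}_d(\R)$, $d\geq 3$, be an infinite finitely generated group preserving a strictly convex domain of $\mathbb{P}(\R^d)$. Then $\Gamma$ is strongly convex cocompact if and only if it is undistorted.
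\end{corollary}

Divergence also arises from proper actions. Let $\mathbb{H}^{p,q}=\mathsf{O}(p,q+1)/\mathsf{O}(p,q)$.

\begin{corollary}\label{corProper}
Let $p>q\geq0$. Every finitely generated undistorted subgroup of $\mathsf{O}(p,q+1)$ acting properly discontinuously on $\mathbb{H}^{p,q}$ is word hyperbolic.
\end{corollary}

This was known for sharp actions, which are those with a linear gap \cite{GGKW,KLP2}. Cocompact actions are sharp by a theorem of Kassel--Tholozan \cite{KT}.

\subsection{The cross-ratio estimate}
The main new tool is a statement about matrices.

\begin{theorem}\label{thmCR}
For all $d\geq2$, $L\geq1$ and $\eta>0$ there is $A>0$ with the following property. Let $g_0,\dots,g_m$ and $g'_0,\dots,g'_n$ be sequences in $\GL_d(\R)$ such that all the matrices $(g_s^{-1}g_{s+1})^{\pm1}$ and $(g_t'^{-1}g'_{t+1})^{\pm1}$ have norm at most $e^L$. If $\log\frac{\sigma_1}{\sigma_2}(g_t'^{-1}g_s)\geq A$ for all $s,t$, then
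$$\left|\log\frac{\sigma_1(g_n'^{-1}g_0)\,\sigma_1(g_0'^{-1}g_m)}{\sigma_1(g_0'^{-1}g_0)\,\sigma_1(g_n'^{-1}g_m)}\right|\leq\eta\,(m+n).$$
\end{theorem}

The left-hand side is a sum of $mn$ small terms, so the bound $\eta mn$ is elementary. The point is that the area $mn$ can be replaced by the perimeter, with $A$ independent of $m$ and $n$. The proof is an induction on $d$. Where the two sequences are far apart in the symmetric space, some gap is large and the dimension drops. Where they come close, the triangle inequality allows us to cut them at a small cost. A bootstrap makes the total cost summable over all scales.

\subsection*{Comparison to earlier work}
The proof of hyperbolicity in \cite{KLP2} rests on a Morse lemma for uniformly regular quasigeodesics, and the proof in \cite{BPS} on dominated splittings. Neither structure is present under the hypotheses of Theorem \ref{thmA}, since there are undistorted divergent groups which are not Anosov (see \cite{KL}, \cite[Ex.~10.1]{Ts} and \S\ref{sec:ex}). To our knowledge their hyperbolicity was not known.

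Earlier characterizations involving transversality assume a boundary map defined on $\partial_\infty\Gamma$, as in \cite[Thm.~1.3]{GGKW} and \cite[Thm.~1.1]{Ts}, or a conicality or expansion condition at the limit set, as in \cite{KLP1}. Theorem \ref{thmB} replaces these by \eqref{undist}.

Two of our ingredients are standard. The passage from a bound on detours to the Morse property follows the usual proof of the Morse lemma \cite[III.H.1.7]{BH}; compare the criteria of \cite{DMS,ADT}. Lemma \ref{product} is the familiar estimate for products in transverse position; see \cite[App.~A]{BPS}.

\subsection*{Organization of the paper}
Notation and quoted results are collected in \S\ref{sec:bg}. Theorem \ref{thmCR} is proved in \S\ref{sec:cr}, and Theorems \ref{thmA} and \ref{thmStable} in \S\ref{sec:morse}. Theorem \ref{thmB}, whose proof is independent of these two sections, is proved in \S\ref{sec:anosov} together with Corollary \ref{corG}. The two applications are in \S\ref{sec:app}, and \S\ref{sec:ex} contains examples.

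\section{Background}\label{sec:bg}

\subsection*{Conventions}
Intervals $[a,b]$ are intervals of integers. The norm of a matrix is $\|g\|=\sigma_1(g)$. For $g\in\GL_d(\R)$ we put
$$\alpha(g)=\log\frac{\sigma_1(g)}{\sigma_2(g)},\qquad h(g)=\log\frac{\sigma_1(g)}{\sigma_d(g)} .$$

\subsection{The space of Euclidean norms}
Let $V$ be a real vector space of dimension $d$ and $\cN(V)$ the set of Euclidean norms on $V$. For $x,y\in\cN(V)$, let $\mu_1(x,y)\geq\dots\geq\mu_d(x,y)$ be the logarithms of the singular values of the identity map $(V,x)\to(V,y)$. Put
$$\alpha(x,y)=(\mu_1-\mu_2)(x,y),\qquad h(x,y)=(\mu_1-\mu_d)(x,y),$$
$$\dist(x,y)=\max_{v\neq0}\Big|\log\frac{\|v\|_y}{\|v\|_x}\Big| .$$
Then $\dist$ is a metric and $h\leq2\dist$. Since $e^{\mu_1}$ is an operator norm,
\begin{equation}\label{triangle}
\mu_1(x,z)\leq\mu_1(x,y)+\mu_1(y,z),\qquad \mu_1(x,y)+\mu_1(y,x)=h(x,y).
\end{equation}
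The min--max description of singular values gives
\begin{equation}\label{lip}
|\mu_i(x,y)-\mu_i(x',y')|\leq\dist(x,x')+\dist(y,y').
\end{equation}
An \emph{$L$-path} is a finite sequence in $\cN(V)$ whose consecutive terms are at distance at most $L$.

Every Euclidean norm on $\R^d$ has the form $x_g=\|g^{-1}\cdot\|$ with $g\in\GL_d(\R)$, and
$$\mu_i(x_g,x_{g'})=\log\sigma_i(g'^{-1}g).$$
The symmetric space $\SL_d(\R)/\mathsf{SO}(d)$ is the set of norms $x_g$ with $\det g=1$. On it, $\dist$ and $h$ are both bi-Lipschitz equivalent to the Riemannian distance.

\subsection{Exterior powers}\label{sec:ext}
For $g\in\GL_d(\R)$ and $1\leq k\leq d-1$ we have
$$\alpha(\wedge^kg)=\log\frac{\sigma_k(g)}{\sigma_{k+1}(g)},\qquad h(\wedge^kg)\geq h(g),\qquad \|\wedge^kg\|\leq\|g\|^k .$$
When they are defined, the line $U_1(\wedge^kg)$ is $\wedge^kU_k(g)$, and the hyperplane $U_{\binom dk-1}(\wedge^kg)$ is the annihilator of $\wedge^{d-k}U_{d-k}(g)$ for the wedge product. Consequently, if $\rho$ is undistorted, is $P_k$-divergent, or satisfies condition (iii) of Theorem \ref{thmB}, then $\wedge^k\rho$ has the same property with $k=1$.

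Note also that $\frac{\sigma_{d-k}}{\sigma_{d-k+1}}(g)=\frac{\sigma_k}{\sigma_{k+1}}(g^{-1})$. So a $P_k$-divergent representation is $P_{d-k}$-divergent, and its limit flags are well defined.

\subsection{Anosov representations}
We use the following two results.

\begin{theorem}[\cite{KLP2,BPS}]\label{KLP}
Let $\Gamma$ be finitely generated and $\rho:\Gamma\to\GL_d(\R)$ a representation. Then $\Gamma$ is word hyperbolic and $\rho$ is $P_k$-Anosov if and only if there are $c,C>0$ with $\log\frac{\sigma_k}{\sigma_{k+1}}(\rho(\gamma))\geq c|\gamma|-C$ for all $\gamma\in\Gamma$.
\end{theorem}

\begin{theorem}[\cite{GW,GGKW,BPS}]\label{limitmaps}
A $P_k$-Anosov representation $\rho$ has continuous limit maps $\xi^+:\partial_\infty\Gamma\to\mathsf{Gr}_k(\R^d)$ and $\xi^-:\partial_\infty\Gamma\to\mathsf{Gr}_{d-k}(\R^d)$ with $\xi^+(z)\oplus\xi^-(z')=\R^d$ for $z\neq z'$. If $\gamma_n\to z\in\partial_\infty\Gamma$, then $U_k(\rho(\gamma_n))\to\xi^+(z)$ and $U_{d-k}(\rho(\gamma_n))\to\xi^-(z)$.
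\end{theorem}

\section{The cross-ratio estimate}\label{sec:cr}

In this section we prove Theorem \ref{thmCR}. Fix two $L$-paths $(x_s)_{s\in I}$ and $(y_t)_{t\in J}$ in $\cN(V)$, and write
$$f(s,t)=\mu_1(x_s,y_t),\qquad h(s,t)=h(x_s,y_t).$$
A \emph{rectangle} is a subset $R=[a,b]\times[c,e]$ of $I\times J$. Its \emph{cross-ratio} and its \emph{size} are
$$\cro(R)=f(a,e)+f(b,c)-f(a,c)-f(b,e),\qquad p(R)=(b-a)+(e-c).$$
The cross-ratio is additive when a rectangle is cut along a horizontal or vertical line. It changes sign when one of the paths is reversed. By \eqref{lip},
\begin{equation}\label{strip}
|\cro(R)|\leq 2L\,(b-a).
\end{equation}
In this notation Theorem \ref{thmCR} is the following statement.

\medskip
\noindent $(\ast_d)$ \emph{For all $L\geq1$ and $\eta>0$ there is $A$ such that, if $\dim V=d$ and $\alpha(x_s,y_t)\geq A$ on $I\times J$, then $|\cro(I\times J)|\leq\eta\,p(I\times J)$.}
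\medskip

When $d=1$, the function $f$ is the sum of a function of $s$ and a function of $t$, so all cross-ratios vanish. We take this as the base of the induction.

\subsection{Three lemmas}

\begin{lemma}\label{unit}
For all $d,L$ and $\varepsilon>0$ there is $A$ such that $\alpha(x_s,y_t)\geq A$ implies $|\cro([s,s+1]\times[t,t+1])|\leq\varepsilon$.
\end{lemma}

\begin{proof}
Choose orthonormal bases for the four norms involved. The cross-ratio then takes the form
$$\log\frac{\|ug\|\,\|gv\|}{\|g\|\,\|ugv\|},$$
where $u^{\pm1},v^{\pm1}$ have norm at most $e^L$ and $\alpha(g)=\alpha(x_s,y_t)$. We may rescale so that $\|g\|=1$. The expression is continuous on the compact set of all such triples $(u,g,v)$, with singular $g$ allowed, and it vanishes when $g$ has rank one. Since $\sigma_2(g)\leq e^{-A}$, the lemma follows.
\end{proof}

The next lemma says that cutting a rectangle at a point where the paths are close loses little. The inequality holds in one direction only.

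\begin{lemma}\label{cut}
Let $(s,t)\in R=[a,b]\times[c,e]$, and put $R_1=[a,s]\times[c,t]$ and $R_2=[s,b]\times[t,e]$. Then $p(R)=p(R_1)+p(R_2)$ and
$$\cro(R)\leq\cro(R_1)+\cro(R_2)+2h(s,t).$$
\end{lemma}

\begin{proof}
The difference $\cro(R)-\cro(R_1)-\cro(R_2)$ equals
$$\big[f(a,e)-f(a,t)-f(s,e)+f(s,t)\big]+\big[f(b,c)-f(b,t)-f(s,c)+f(s,t)\big].$$
By \eqref{triangle},
$$f(a,e)\leq\mu_1(x_a,y_t)+\mu_1(y_t,x_s)+\mu_1(x_s,y_e)=f(a,t)+h(s,t)-f(s,t)+f(s,e).$$
So the first bracket is at most $h(s,t)$. The second is treated in the same way, with $(b,c)$ in place of $(a,e)$.
\end{proof}

Where some gap is large compared with the rectangle, the dimension can be lowered.

\begin{lemma}\label{reduce}
Let $R=[a,b]\times[c,e]$ have sides of length at most $w$. Suppose that $(\mu_k-\mu_{k+1})(x_a,y_c)\geq4Lw+1$ for some $1\leq k<d$. Then there are a $k$-dimensional space $V_1$ and $L$-paths $(x'_s)_{s\in[a,b]}$, $(y'_t)_{t\in[c,e]}$ in $\cN(V_1)$ such that
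$$|\mu_i(x'_s,y'_t)-\mu_i(x_s,y_t)|\leq1\qquad\text{for }(s,t)\in R\text{ and }1\leq i\leq k.$$
\end{lemma}

\begin{proof}
Write $\mu_i^0=\mu_i(x_a,y_c)$. Take a basis $v_1,\dots,v_d$ which is orthonormal for $x_a$ and orthogonal for $y_c$, with $\|v_i\|_{y_c}=e^{\mu_i^0}$. Let $V_1$ be spanned by the first $k$ vectors and $V_2$ by the others, and let $\pi$ be the projection onto $V_1$ along $V_2$. For $(s,t)\in R$, the operator norm of $\mathrm{Id}-\pi:(V,x_s)\to(V,y_t)$ is at most
$$e^{\mu^0_{k+1}+2Lw}\leq e^{\mu_k^0-2Lw-1}\leq e^{-1}e^{\mu_k(x_s,y_t)},$$
where the last step is \eqref{lip}. Singular values are $1$-Lipschitz for the operator norm. Hence for $i\leq k$, the $i$-th singular value of $\pi:(V,x_s)\to(V,y_t)$ lies between $(1-e^{-1})e^{\mu_i(x_s,y_t)}$ and $(1+e^{-1})e^{\mu_i(x_s,y_t)}$.

Let $x'_s$ be the quotient norm of $x_s$ on $V/V_2\cong V_1$, and let $y'_t$ be the restriction of $y_t$ to $V_1$. Neither operation increases $\dist$, so these are $L$-paths. The nonzero singular values of $\pi:(V,x_s)\to(V,y_t)$ are exactly the numbers $e^{\mu_i(x'_s,y'_t)}$. As $|\log(1\pm e^{-1})|<1$, the lemma follows.
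\end{proof}

\subsection{Separated rectangles}
For $\lambda\geq1$, call a rectangle $R$ \emph{$\lambda$-separated} if $h(s,t)\geq p(R)/\lambda$ for all $(s,t)\in R$. Define
$$\psi(\lambda)=\max\Big(\{0\}\cup\Big\{\frac{\cro(R)}{p(R)}: R\subset I\times J\text{ is $\lambda$-separated},\ p(R)>0\Big\}\Big).$$

\begin{proposition}\label{base}
Let $d\geq2$ and assume $(\ast_k)$ for all $k<d$. For all $L,\lambda\geq1$ and $\eta>0$ there is $A$ such that $\psi(\lambda)\leq\eta$ whenever $\dim V=d$ and $\alpha(x_s,y_t)\geq A$ on $I\times J$.
\end{proposition}

\begin{proof}
Put $N=\lceil16Ld\lambda\rceil$ and $p_0=\max\{8Ld\lambda,\ 8N^2/\eta\}$. Choose $A$ so large that
\begin{itemize}
\item Lemma \ref{unit} holds with $\varepsilon=\eta/p_0$;
\item for each $2\leq k<d$, the number $A-2$ is an admissible threshold in $(\ast_k)$ for the constants $L$ and $\eta/(2N^2)$.
\end{itemize}
Let $R$ be $\lambda$-separated and $p=p(R)$. If $p\leq p_0$, then $R$ consists of at most $p^2$ unit squares, so $\cro(R)\leq p^2\eta/p_0\leq\eta p$.

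Suppose $p>p_0$, and let $w=\lfloor p/(8Ld\lambda)\rfloor$. Then $w\geq1$ and $p\leq Nw$. We may therefore divide $R$ into at most $N^2$ rectangles $R'$ with sides of length at most $w$. At the lower left corner of $R'$ we have $h\geq p/\lambda$. So at that corner, for some $k<d$,
$$\mu_k-\mu_{k+1}\geq \frac{p}{d\lambda}\geq 8Lw\geq4Lw+1 .$$
Lemma \ref{reduce} gives two $L$-paths in dimension $k$ whose cross-ratio differs from $\cro(R')$ by at most $4$. If $k\geq2$, they satisfy $\alpha(x'_s,y'_t)\geq A-2$. By $(\ast_k)$,
$$\cro(R')\leq\frac{\eta}{2N^2}\,p+4 .$$
Summing over $R'$ gives $\cro(R)\leq\eta p/2+4N^2\leq\eta p$.
\end{proof}

Proposition \ref{base} requires a threshold which depends on $\lambda$. The following estimate removes this dependence.

\begin{proposition}\label{double}
Suppose that $h\geq1$ on $I\times J$. Then for every $\lambda\geq1$,
$$\psi(2\lambda)\leq\psi(\lambda)+\frac{10L}{\sqrt\lambda}.$$
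\end{proposition}

\begin{proof}
Let $R$ be $2\lambda$-separated and $p=p(R)$. If $p\leq\lambda$, then $R$ is $\lambda$-separated because $h\geq1$, and there is nothing to prove. Assume $p>\lambda$, and put $r=\lceil p/\sqrt\lambda\,\rceil$. Then $r\leq p$ and $r\leq2p/\sqrt\lambda$. Call a point of $R$ \emph{close} if $h<p/\lambda$ at that point.

Consider sequences $z_0,\dots,z_n$ of points of $R$ which are nondecreasing in both coordinates and run from the lower left corner of $R$ to the upper right corner. Let $R_i$ be the rectangle with opposite corners $z_{i-1}$ and $z_i$. We require that $z_1,\dots,z_{n-1}$ be close and that $p(R_i)\geq r$ for all $i$. The two corners alone form such a sequence. Since $\sum_ip(R_i)=p$, we always have $n\leq p/r\leq\sqrt\lambda$. Choose a sequence with $n$ maximal. Repeated use of Lemma \ref{cut} gives
\begin{equation}\label{sum}
\cro(R)\leq\sum_{i=1}^n\cro(R_i)+2n\frac p\lambda\leq\sum_{i=1}^n\cro(R_i)+\frac{2p}{\sqrt\lambda}.
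\end{equation}

If $p(R_i)\leq p/2$, then $h\geq p/(2\lambda)\geq p(R_i)/\lambda$ on $R_i$. So $R_i$ is $\lambda$-separated and $\cro(R_i)\leq\psi(\lambda)p(R_i)$.

At most one index has $p(R_i)>p/2$. For this index write $R_i=[a,b]\times[c,e]$. We claim that
\begin{equation}\label{big}
\cro(R_i)\leq\psi(\lambda)p(R_i)+4Lr .
\end{equation}
If $b-a<2r$, this follows from \eqref{strip}. Otherwise let $R'=[a+r,b-r]\times[c,e]$. A close point of $R'$ could be inserted between $z_{i-1}$ and $z_i$, contrary to the maximality of $n$. Hence $h\geq p/\lambda\geq p(R')/\lambda$ on $R'$, and $R'$ is $\lambda$-separated. By \eqref{strip}, each of the two remaining strips of $R_i$ has cross-ratio at most $2Lr$. This proves \eqref{big}.

Substituting in \eqref{sum} and using $r\leq 2p/\sqrt\lambda$ gives $\cro(R)\leq\psi(\lambda)p+(8L+2)p/\sqrt\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmCR}]
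We prove $(\ast_d)$ by induction on $d$. Given $L$ and $\eta$, fix $\lambda\geq1$ with $35L/\sqrt\lambda\leq\eta/2$. Let $A\geq1$ be given by Proposition \ref{base} for $L$, $\lambda$ and $\eta/2$. Suppose that $\alpha(x_s,y_t)\geq A$ on $I\times J$. Then $h\geq\alpha\geq1$, so Proposition \ref{double} applies, and for all $j\geq0$
$$\psi(2^j\lambda)\leq\frac\eta2+\frac{10L}{\sqrt\lambda}\sum_{i\geq0}2^{-i/2}\leq\eta .$$
Since $h\geq1$, the rectangle $I\times J$ is $2^j\lambda$-separated for large $j$. Hence $\cro(I\times J)\leq\eta\,p(I\times J)$. Applying this after reversing one of the paths gives the lower bound.
\end{proof}

\section{A Morse lemma for divergent maps}\label{sec:morse}

Let $Y$ be a connected graph, not necessarily locally finite, with path metric $d_Y$. Let $F$ be a map from the vertices of $Y$ to $\cN(V)$ which sends adjacent vertices to norms at distance at most $L$. An edge path $c=(c_0,\dots,c_n)$ is \emph{$(K,C)$-undistorted} if
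$$h(F(c_i),F(c_j))\geq\frac{|i-j|}K-C\qquad\text{for all }i,j .$$
Since $h\leq2\dist$, such a path satisfies
\begin{equation}\label{qg}
d_Y(c_i,c_j)\geq\frac1{2L}\Big(\frac{|i-j|}K-C\Big).
\end{equation}
An edge path is \emph{$Q$-taut} if each of its subpaths has length at most $Q(\ell+1)$, where $\ell$ is the distance between the endpoints of the subpath. Every quasigeodesic between vertices is at bounded Hausdorff distance from a $Q$-taut path with the same endpoints, where the bound and $Q$ depend only on its constants \cite[III.H.1.11]{BH}.

\begin{proposition}\label{morse}
For all $d\geq2$ and $L,K,Q\geq1$ there is $A$ with the following property. Suppose that $\dim V=d$ and that, for some $r\geq1$,
\begin{equation}\label{reg}
d_Y(y,y')\geq r\quad\Longrightarrow\quad\alpha(F(y),F(y'))\geq A .
\end{equation}
Then for each $C\geq0$ there is $D$ such that any $(K,C)$-undistorted path $c$ and any $Q$-taut path $\tau$ with the same endpoints are at Hausdorff distance at most $D$.
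\end{proposition}

\begin{proof}
Put $T=\lceil4LK\rceil+1$ and $M=(2T+3)(Q+1)$. Let $A$ be given by Theorem \ref{thmCR} for $d$, $L$ and $\eta=1/(2KM)$. Put $r'=\lceil K(2Lr+C)\rceil$. By \eqref{qg}, $d_Y(c_i,c_j)\geq r$ whenever $|i-j|\geq r'$.

Let $\Delta=\max_id_Y(c_i,\tau)$, attained at $i=m$. We first show that
\begin{equation}\label{Delta}
\Delta\leq\Delta_0:=2+2K(C+4Lr').
\end{equation}
We may assume $\Delta\geq2r'$. The endpoints of $c$ lie on $\tau$, so $\Delta\leq m\leq n-\Delta$. Put
$$u=\lfloor\Delta/2\rfloor,\qquad a=\max\{0,m-T\Delta\},\qquad b=\min\{n,m+T\Delta\}.$$
Then $a\leq m-u-r'$ and $m+u+r'\leq b$. Let $\beta$ be the subpath $(c_{m-u},\dots,c_{m+u})$. Let $\beta'$ be the path from $c_{m-u-r'}$ to $c_{m+u+r'}$ formed by the following five pieces:
\begin{enumerate}
\item the path $c$, run backwards from $c_{m-u-r'}$ to $c_a$;
\item a shortest path from $c_a$ to $\tau$;
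\item a subpath of $\tau$, run in either direction;
\item a shortest path from $\tau$ to $c_b$;
\item the path $c$, run backwards from $c_b$ to $c_{m+u+r'}$.
\end{enumerate}

We check that $\beta'$ stays at distance at least $r$ from $\beta$. For (1) and (5) this is the choice of $r'$. Points of $\tau$ are at distance at least $\Delta-u\geq r$ from $\beta$. Piece (2) has length at most $\Delta$, and is a single point of $\tau$ if $a=0$. If $a>0$, then \eqref{qg} gives
$$d_Y(c_a,\beta)\geq\frac1{2L}\Big(\frac{(T-1)\Delta}K-C\Big)\geq2\Delta-C\geq\Delta+r,$$
so piece (2) is at distance at least $r$ from $\beta$. Piece (4) is symmetric.

The endpoints of piece (3) are at distance at most $(2T+2)\Delta$. So the lengths of $\beta$ and $\beta'$ add up to at most
$$\Delta+2T\Delta+2\Delta+Q\big((2T+2)\Delta+1\big)\leq M\Delta .$$
By \eqref{reg} and Theorem \ref{thmCR}, the cross-ratio of the $L$-paths $F(\beta)$ and $F(\beta')$ is at most $\eta M\Delta=\Delta/(2K)$.

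On the other hand, let $x=F(c_{m-u})$ and $x'=F(c_{m+u})$. The endpoints of $F(\beta')$ are within $Lr'$ of $x$ and $x'$ respectively. By \eqref{lip} and \eqref{triangle}, the same cross-ratio is at least
$$\mu_1(x,x')+\mu_1(x',x)-4Lr'=h(x,x')-4Lr'\geq\frac{\Delta-1}K-C-4Lr'.$$
Comparing the two bounds gives \eqref{Delta}.

Now let $z$ be a vertex of $\tau$, dividing it into an initial part $\tau^-$ and a final part $\tau^+$. Let $i$ be the last index with $d_Y(c_i,\tau^-)\leq\Delta_0$. If $i=n$, then $c_i\in\tau^+$. If $i<n$, then $d_Y(c_{i+1},\tau^+)\leq\Delta_0$ by \eqref{Delta}. In both cases $z$ lies on a subpath of $\tau$ whose endpoints are at most $2\Delta_0+1$ apart, one of them being within $\Delta_0$ of $c$. Hence $d_Y(z,c)\leq D:=\Delta_0+Q(2\Delta_0+2)$.
\end{proof}

\begin{proposition}\label{hyp}
Let $A$ be the constant of Proposition \ref{morse} for $d,L,K$ and $Q=3$. Suppose that \eqref{reg} holds for some $r$, and that there is $C$ such that every geodesic of $Y$ is $(K,C)$-undistorted. Then $Y$ is Gromov hyperbolic.
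\end{proposition}

\begin{proof}
Consider a geodesic triangle with vertices $y_1,y_2,y_3$. Let $w$ be a vertex of the side $[y_1,y_2]$ nearest to $y_3$. If $v\in[y_1,w]$ and $v'\in[w,y_3]$, then $d_Y(w,v')\leq d_Y(v,v')$, and therefore $d_Y(v,w)+d_Y(w,v')\leq3d_Y(v,v')$. So $[y_1,w]\cup[w,y_3]$ is $3$-taut. By Proposition \ref{morse} it lies within $D$ of the side $[y_1,y_3]$. Likewise $[y_2,w]$ lies within $D$ of $[y_2,y_3]$. Thus triangles are uniformly slim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
The first assertion follows from the second. Let $Y$ be the Cayley graph of $\Gamma$, and put $F(\gamma)=x_{\wedge^k\rho(\gamma)}$. By \S\ref{sec:ext}, adjacent vertices are sent to norms at distance at most $dL$, every geodesic is $(K,C)$-undistorted, and
$$\alpha(F(\gamma),F(\gamma'))=\log\frac{\sigma_k}{\sigma_{k+1}}\big(\rho(\gamma'^{-1}\gamma)\big).$$
The theorem follows from Proposition \ref{hyp}, taking for $A$ the largest of the constants attached to the dimensions $\binom dk$, $1\leq k<d$.
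\end{proof}

\begin{proof}[Proof of Theorem \ref{thmStable}]
Keep $Y$ and $F$ as above. By divergence, \eqref{reg} holds for every $A$, with $r$ depending on $A$. Fix a finite generating set of $\Gamma'$ and write each of its elements as a word in $S$. This turns geodesics of $\Gamma'$ into edge paths of $Y$. These are $(K,C)$-undistorted for uniform $K,C$, because $\rho|_{\Gamma'}$ is undistorted. By \eqref{qg}, $\Gamma'$ is quasi-isometrically embedded in $\Gamma$. By Proposition \ref{morse}, every $Q$-taut path joining two points of $\Gamma'$ is uniformly close to one of these paths. Hence $\Gamma'$ is stable.

Finally, if $\rho(\gamma)$ has eigenvalues of moduli $\ell>\ell'$, then $h(\rho(\gamma^n))\geq|n|\log(\ell/\ell')$. So $\rho|_{\langle\gamma\rangle}$ is undistorted.
\end{proof}

\begin{corollary}\label{metric}
Let $Z$ be a geodesic metric space and $F:Z\to\SL_d(\R)/\mathsf{SO}(d)$ a quasi-isometric embedding. Suppose that for some $k$ we have $(\mu_k-\mu_{k+1})(F(z),F(z'))\to\infty$ uniformly as $d_Z(z,z')\to\infty$. Then $Z$ is Gromov hyperbolic.
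\end{corollary}

\begin{proof}
Let $Y$ be the graph with vertex set $Z$ in which points at distance at most $1$ are adjacent. It is quasi-isometric to $Z$. Compose $F$ with the map $x_g\mapsto x_{\wedge^kg}$ and apply Proposition \ref{hyp}.
\end{proof}

\section{Characterization of Anosov representations}\label{sec:anosov}

In this section we prove Theorem \ref{thmB} and Corollary \ref{corG}. Write $U(g)=U_1(g)$ and $H(g)=U_{d-1}(g)$, and let $d_{\mathbb P}$ be the angle metric on $\mathbb P(\R^d)$. The idea is that a word geodesic can make linear progress in the symmetric space only if, from some of its points, its two endpoints are seen in different directions. At such a point transversality makes the gap superadditive up to a constant.

\begin{lemma}\label{product}
If $H(g)$ and $U(g')$ are defined and $\sin\angle(U(g'),H(g))\geq\delta>0$, then
$$\alpha(g^{-1}g')\geq\alpha(g^{-1})+\alpha(g')+2\log\delta .$$
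\end{lemma}

\begin{proof}
A unit vector $v\in U(g')$ has a component of length at least $\delta$ orthogonal to $H(g)$. Hence $\|g^{-1}v\|\geq\delta\|g^{-1}\|$, and $\|g^{-1}g'\|\geq\delta\|g^{-1}\|\,\|g'\|$. Now use the identity $\alpha(g)=2\log\|g\|-\log\|\wedge^2g\|$ and the submultiplicativity of the norm on $\wedge^2\R^d$.
\end{proof}

\begin{lemma}\label{increment}
Let $\Sigma\subset\GL_d(\R)$ be finite and $\varepsilon_0>0$. There are $\varepsilon,A>0$ such that, if $\alpha(g),\alpha(g')\geq A$ and $d_{\mathbb P}(U(g),U(g'))<\varepsilon$, then
$$\left|\log\frac{\|sg\|}{\|g\|}-\log\frac{\|sg'\|}{\|g'\|}\right|\leq\varepsilon_0\qquad\text{for all }s\in\Sigma .$$
\end{lemma}

\begin{proof}
Otherwise, after normalizing to norm one and passing to a limit, we obtain two rank one matrices $g,g'$ with the same image for which the left-hand side is at least $\varepsilon_0$. But then both quotients equal $\|sv\|$, where $v$ is a unit vector spanning the common image.
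\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Assume (i). By Theorem \ref{KLP}, $\rho$ is undistorted and $P_k$-divergent. By Theorem \ref{limitmaps}, its limit flags are the pairs $(\xi^+(z),\xi^-(z))$ with $z\in\partial_\infty\Gamma$, and distinct ones are transverse. This gives (ii). Clearly (ii) implies (iii).

Assume (iii). By Theorem \ref{KLP} it suffices to show that the $k$-th gap grows linearly. By \S\ref{sec:ext} we may take $k=1$. Let $K,C$ be as in \eqref{undist}, and let $L\geq1$ satisfy $\|\rho(s)\|\leq e^L$ for $s\in S$. Let $\varepsilon$ and $A$ be given by Lemma \ref{increment} for $\Sigma=\rho(S)$ and $\varepsilon_0=1/(2K)$.

There are $0<\delta<1$ and $r$ such that, whenever $|\gamma|,|\gamma'|\geq r$,
\begin{equation}\label{unif}
d_{\mathbb P}\big(U(\rho(\gamma)),U(\rho(\gamma'))\big)\geq\varepsilon\quad\Longrightarrow\quad\sin\angle\big(U(\rho(\gamma')),H(\rho(\gamma))\big)\geq\delta .
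\end{equation}
Indeed, otherwise compactness would give limit flags $(x,H)$ and $(x',H')$ with $x\neq x'$ and $x'\subset H$, contrary to (iii). Put $B=-2\log\delta$. By divergence we may increase $r$ so that it is a positive integer and
\begin{equation}\label{start}
\alpha(\rho(\gamma))\geq\max\{A,B+1\}\qquad\text{whenever }|\gamma|\geq r .
\end{equation}
Let $n_0=2K(C+4Lr)$.

\medskip
\noindent\emph{Claim. Every $\gamma\in\Gamma$ with $|\gamma|>n_0$ can be written as $\gamma'\gamma''$ with $|\gamma|=|\gamma'|+|\gamma''|$, with $|\gamma'|,|\gamma''|\geq r$, and with}
$$\alpha(\rho(\gamma))\geq\alpha(\rho(\gamma'))+\alpha(\rho(\gamma''))-B .$$

Let $e=\gamma_0,\gamma_1,\dots,\gamma_n=\gamma$ be a geodesic. Put
$$g_i=\rho(\gamma_i^{-1}),\qquad g'_i=\rho(\gamma_i^{-1}\gamma),\qquad\Theta(i)=\log\|g_i\|-\log\|g'_i\| .$$
Then
$$\Theta(n)-\Theta(0)=\log\|\rho(\gamma^{-1})\|+\log\|\rho(\gamma)\|=h(\rho(\gamma))\geq\frac nK-C .$$
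The pair $(g_{i+1},g'_{i+1})$ is obtained from $(g_i,g'_i)$ by multiplying both entries on the left by the same element of $\rho(S)$. In particular $|\Theta(i+1)-\Theta(i)|\leq2L$.

Suppose that $d_{\mathbb P}(U(g_i),U(g'_i))<\varepsilon$ for all $i\in[r,n-r]$. By \eqref{start} and Lemma \ref{increment}, $|\Theta(i+1)-\Theta(i)|\leq1/(2K)$ for these $i$. Hence
$$\frac nK-C\leq\frac n{2K}+4Lr,$$
which contradicts $n>n_0$. So $d_{\mathbb P}(U(g_i),U(g'_i))\geq\varepsilon$ for some $i\in[r,n-r]$. Since $g_i^{-1}g'_i=\rho(\gamma)$, the Claim follows from \eqref{unif} and Lemma \ref{product}, with $\gamma'=\gamma_i$ and $\gamma''=\gamma_i^{-1}\gamma$.

\medskip
We now show by induction on $|\gamma|$ that
$$\alpha(\rho(\gamma))-B\geq|\gamma|/n_0\qquad\text{whenever }|\gamma|\geq r .$$
For $r\leq|\gamma|\leq n_0$ this follows from \eqref{start}. For $|\gamma|>n_0$, the Claim gives
$$\alpha(\rho(\gamma))-B\geq\big(\alpha(\rho(\gamma'))-B\big)+\big(\alpha(\rho(\gamma''))-B\big)\geq\frac{|\gamma'|+|\gamma''|}{n_0}=\frac{|\gamma|}{n_0}.$$
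Thus the gap grows linearly, and (i) holds.
\end{proof}

\subsection{Semisimple Lie groups}\label{sec:ss}
Let $G$ and $\theta$ be as in Corollary \ref{corG}, and let $\mu$ be the Cartan projection of $G$. A representation $\rho$ is \emph{$P_\theta$-divergent} if $\beta(\mu(\rho(\gamma)))\to\infty$ as $|\gamma|\to\infty$, for each $\beta\in\theta$. When $\theta$ is invariant under the opposition involution, $\rho$ is \emph{$P_\theta$-transverse} if in addition distinct points of its limit set in $G/P_\theta$ are transverse \cite{KLP1,CZZ}. Anosov representations are transverse \cite{KLP1}.

\begin{proof}[Proof of Corollary \ref{corG}]
By \cite[\S3]{GGKW}, there is an irreducible representation $\tau:G\to\SL_d(\R)$ with the following properties, for a suitable inner product on $\R^d$.
\begin{itemize}
\item Its highest weight is a positive combination of the fundamental weights of $\theta$, and $\alpha(\tau(g))=\min_{\beta\in\theta}\beta(\mu(g))$ for all $g\in G$.
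\item It induces embeddings of $G/P_\theta$ and of the opposite flag manifold into $\mathbb P(\R^d)$ and $\mathsf{Gr}_{d-1}(\R^d)$. These preserve transversality and respect Cartan decompositions.
\item The representation $\rho$ is $P_\theta$-Anosov if and only if $\tau\circ\rho$ is $P_1$-Anosov.
\end{itemize}
Since $\theta$ meets every simple factor, $\tau$ is nontrivial on each of them. So $h(\tau(g))\geq c\|\mu(g)\|$ for some $c>0$, and $\tau\circ\rho$ is undistorted. It is $P_1$-divergent if $\rho$ is $P_\theta$-divergent, and $P_1$-transverse if $\rho$ is $P_\theta$-transverse. Now apply Theorems \ref{thmA} and \ref{thmB}.
\end{proof}

\section{Strongly convex cocompact groups and proper actions}\label{sec:app}

We use \cite[Thm.~1.4]{DGK}: an infinite discrete subgroup of $\mathsf{PGL}_d(\R)$ preserving a properly convex domain is strongly convex cocompact if and only if it is word hyperbolic and its inclusion is $P_1$-Anosov.

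\begin{proof}[Proof of Corollary \ref{corConvex}]
A strongly convex cocompact group is Anosov, hence undistorted. Conversely, let $\Gamma$ be undistorted and preserve the strictly convex domain $\Omega$. Then $\Gamma$ is discrete, so it acts properly discontinuously on $\Omega$. Let $\mathcal C$ be an open convex cone over $\Omega$. Lift $\Gamma$ to the group of matrices of determinant $\pm1$ preserving $\mathcal C$. It suffices to verify condition (iii) of Theorem \ref{thmB} with $k=1$.

Let $\gamma_n\in\Gamma$ be distinct elements with $\gamma_n/\|\gamma_n\|\to T$. Then $T(\overline{\mathcal C})\subset\overline{\mathcal C}$. Moreover $\ker T\cap\mathcal C=\emptyset$. Indeed, if $Tv=0$ with $v\in\mathcal C$, then $\pm Tw=T(v\pm w)\in\overline{\mathcal C}$ for all small $w$, which forces $T=0$. For $v\in\mathcal C$, proper discontinuity gives $[Tv]=\lim\gamma_n[v]\in\partial\Omega$. Thus $\partial\Omega$ contains a nonempty open subset of $\mathbb P(\operatorname{im}T)$. By strict convexity, $T$ has rank one. It follows that $\Gamma$ is $P_1$-divergent and that $\lim U(\gamma_n)=\operatorname{im}T\in\partial\Omega$.

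Apply the same argument to a limit $T'$ of $\gamma_n^{-1}/\|\gamma_n^{-1}\|$. It shows that the hyperplane $\lim H(\gamma_n)=\ker T'$ is disjoint from $\Omega$. Since $U(\gamma_n)\subset H(\gamma_n)$, each limit flag $(x,H)$ consists of a point $x\in\partial\Omega$ and a supporting hyperplane at $x$. By strict convexity, $H$ meets $\overline\Omega$ only at $x$. This gives (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{corProper}]
Write $\R^{p,q+1}$ as the orthogonal sum of $q+1$ planes of signature $(1,1)$ and a positive definite subspace. Let $a(t_1,\dots,t_{q+1})$ act on the $i$-th plane with eigenvalues $e^{\pm t_i}$, and trivially on the last summand. By the Cartan decomposition, every $g\in\mathsf O(p,q+1)$ has the form $\kappa\,a(t_1,\dots,t_{q+1})\,\kappa'$, with $\kappa,\kappa'\in\mathsf O(p)\times\mathsf O(q+1)$ and $t_1\geq\dots\geq t_{q+1}\geq0$. Then
$$\log\frac{\sigma_{q+1}(g)}{\sigma_{q+2}(g)}\geq t_{q+1}.$$

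The element $a(t_1,\dots,t_q,0)$ fixes a point $o\in\mathbb H^{p,q}$ lying in the last plane. So $g$ sends $\kappa'^{-1}o$ to $\kappa\,a(0,\dots,0,t_{q+1})\,o$. If $t_{q+1}\leq A$, both points lie in a compact set which depends only on $A$. Hence a group acting properly discontinuously has only finitely many elements with $t_{q+1}\leq A$; this is the easy direction of the properness criterion of Benoist \cite{Ben} and Kobayashi \cite{Ko}. The group is therefore $P_{q+1}$-divergent, and Theorem \ref{thmA} applies.
\end{proof}

\section{Examples and counterexamples}\label{sec:ex}

The following well-known examples show that no hypothesis can be dropped from Theorems \ref{thmA} and \ref{thmB}.

\begin{example}[Transversality]
Let $j,j':F_2\to\SL_2(\R)$ be discrete and faithful, with $j'$ convex cocompact and $j(\gamma_0)$ parabolic for some $\gamma_0$. For $\rho=j\otimes j'$ we have
$$h(\rho(\gamma))=h(j(\gamma))+h(j'(\gamma)),\qquad\alpha(\rho(\gamma))=\min\{\alpha(j(\gamma)),\alpha(j'(\gamma))\}.$$
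So $\rho$ is undistorted and $P_1$-divergent. It is not $P_1$-Anosov, since $\alpha(\rho(\gamma_0^n))=2\log n+O(1)$. Tsouvalas \cite[Ex.~10.1]{Ts} constructed a strongly irreducible surface group in $\SL_{12}(\R)$ which is undistorted, is $P_1$-divergent and preserves a properly convex domain, but is not $P_k$-Anosov for any $k$. So the conclusion of Theorem \ref{thmA} cannot be upgraded to the Anosov property. Nor can strict convexity be weakened to proper convexity in Corollary \ref{corConvex}.
\end{example}

\begin{example}[Distortion]
A nonuniform lattice in $\mathsf{SO}(3,1)<\SL_4(\R)$ is finitely generated and $P_1$-transverse. It contains $\mathbb Z^2$, so it is not word hyperbolic.
\end{example}

\begin{example}[Divergence]
A lattice in the group of positive diagonal matrices of $\SL_3(\R)$ is an undistorted copy of $\mathbb Z^2$. In accordance with Theorem \ref{thmA}, it has infinitely many elements at bounded distance from each wall.

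Now pair this representation of $\mathbb Z^2$ with a discrete and faithful parabolic representation into $\mathsf{SO}_0(3,1)$. The result is a quasi-isometric embedding into $\SL_3(\R)\times\mathsf{SO}_0(3,1)$ which is divergent for the simple root of the second factor. Hence in Corollary \ref{corG} the set $\theta$ has to meet every simple factor.
\end{example}

\end{document}
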